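\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\e}{^{\varepsilon}}
\newcommand{\ab}{^{\mathrm{ab}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\phi}{\varphi}

\title{Hyperbolic surfaces with gaps at preassigned points in the spectrum of the maximal abelian covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
T. Sunada conjectured that the Laplace-Beltrami operator on the maximal abelian covering of a compact manifold of constant negative curvature has no gaps in its spectrum. We disprove this conjecture for closed orientable surfaces of every genus $g\geq3$, and we also control the position of the gaps. There is an absolute constant $\tau>0$ such that any finitely many points of $(1/4,1/4+\tau^2]$ lie in pairwise different gaps for a suitable hyperbolic surface of genus $g$. The gaps are opened by resonators, as in a construction of A. Khrabustovskyi (2012). His small spheres are replaced by the collars of short separating geodesics.
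\end{abstract}

\section*{Introduction}

Let $X$ be a closed Riemannian manifold. Its \textit{maximal abelian covering} $X\ab$ is the Riemannian covering with deck group $H_1(X,\Z)$. It is a periodic manifold, so the spectrum $\sigma(-\Delta_{X\ab})$ of the Laplace-Beltrami operator is a locally finite union of compact intervals, the first of which starts at $0$. A \textit{gap} is a bounded component of the complement of the spectrum in $\R$. The spectrum of every abelian covering of $X$ is contained in $\sigma(-\Delta_{X\ab})$. Among all abelian coverings, $X\ab$ is therefore the one in which a gap is hardest to open.

If the metric can be chosen freely, gaps do occur. E. B. Davies and E. M. Harrell II \cite{DH} found a periodic conformally flat metric with a gap, and E. L. Green \cite{Green} obtained any finite number of gaps in dimension two. O. Post \cite{Post} produced gaps by joining the period cells through thin necks. This was extended to other coverings by F. Lled\'o and O. Post \cite{LP}, and to all non-compact coverings by R. Schoen and H. Tran \cite{ST}. A. Khrabustovskyi \cite{Kh} placed the edges of the gaps near preassigned points by attaching small spheres to $\R^n$. For periodic divergence type operators in the plane, even infinitely many gaps are possible, as H. Ammari, Y. Gao and J. Qiu \cite{AGQ} have recently shown.

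All these constructions rely on the freedom to modify the metric, or the coefficients, locally. In constant curvature there is no such freedom, and the following conjecture of T. Sunada is recorded in the survey of P. Kuchment \cite[Conjecture 6.4]{Ku}.

\begin{conjecture}
If $X$ is a compact manifold of constant negative curvature, then $\sigma(-\Delta_{X\ab})$ has no gaps.
\end{conjecture}

The basic case is that of a closed orientable surface of genus $g\geq2$, where the deck group is $\Z^{2g}$. (In higher dimensions $H_1(X,\Z)$ can be finite, and such manifolds have to be excluded.) The conjecture has a counterpart for graphs \cite{Su,HS,HN}. In particular, Yu. Higuchi and T. Shirai \cite{HS} proved that the maximal abelian covering of a finite graph whose degrees are all even has no gaps. For surfaces we know of neither a proof nor a counterexample in any genus.

Our main result is that the conjecture is false, and that near $1/4$ the gaps can be put at preassigned points.

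\begin{theorem}[Main Theorem]\label{th1}
There is an absolute constant $\tau>0$ with the following property. Let $g\geq3$, $m\in\N$ and
\[
\tfrac14<\lambda_1<\dots<\lambda_m\leq\tfrac14+\tau^2 .
\]
Then there exists a closed orientable surface $X$ of genus $g$ and curvature $-1$ such that $\lambda_1,\dots,\lambda_m$ belong to $m$ different gaps of $\sigma(-\Delta_{X\ab})$.
\end{theorem}

\begin{remark}
It follows that none of the $\lambda_i$ is an eigenvalue of any finite abelian covering of $X$. The theorem says nothing about genus two, see Remark \ref{rem-open}.
\end{remark}

The idea of the construction comes from \cite{Kh}. There a resonator is attached to the period cell through a narrow opening. It excludes an interval of energies for all quasi-momenta at once. One end of the interval is given by a Dirichlet problem for the resonator, and the other by a Neumann problem. The size of the resonator is then chosen so as to move the interval to the required place. (For a related effect on graphs see \cite{SA}.)

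A hyperbolic surface contains no small spheres. However, the collar of a short geodesic is a long narrow tube, and it resonates at energies just above $1/4$. If the geodesic is separating, the collar lifts isometrically to $X\ab$. We take $g$ one-holed tori and $g-2$ pairs of pants, with all boundary geodesics of the same small length $\eps$, and glue them along a tree. The quasi-momentum then enters only through the tori. The main difficulty is that $g$ resonators interact through the pants, and their excluded intervals must still have a common part. This is a quantitative question. We can answer it because, as $\eps\to0$, our pieces converge to coverings of the modular surface, where the solutions at energy $1/4$ are explicit.

The proof has three steps. First we study the limit pieces at energy $1/4$ and find the excluded interval. Next we compute how a collar transports this interval, and show that for suitable $\eps$ the conditions imposed by the different pieces are incompatible. Finally a compactness argument carries this over to small positive $\eps$.

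Several classical tools are used. The truncation of the zero Fourier mode in a cusp is that of the Maass-Selberg relations and of the pseudo-Laplacians in \cite{LaxP,CdV}. The passage to the limit on degenerating surfaces is in the spirit of \cite{Hej,Wol,Ji}. We prove the statements of this kind that we need.

Section \ref{sec1} collects the facts we quote. In Section \ref{sec2} we construct the surfaces and state Theorem \ref{th2}, which locates the gaps. That theorem is proved in Section \ref{sec3}. In Section \ref{sec4} we choose $\eps$ and obtain Theorem \ref{th1}.

\section{Theoretical background}\label{sec1}

Let $X$ be a closed hyperbolic surface. A character $\theta:H_1(X,\Z)\to\mathbb S^1$ defines a flat unitary line bundle over $X$. We write $-\Delta^\theta_X$ for the Laplace-Beltrami operator on its sections. This operator has discrete spectrum and real-analytic eigensections. By Floquet theory (see e.g. \cite{Post,Ku}),
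\begin{equation}\label{floquet}
\sigma(-\Delta_{X\ab})=\bigcup_\theta\sigma(-\Delta_X^\theta).
\end{equation}

Consider a cylinder with the metric $dr^2+f(r)^2d\omega^2$, $\omega\in\R/\Z$. We denote by $\langle u\rangle(r)$ the mean value of a function $u$ over the circle $r=\mathrm{const}$, and put $u^\perp=u-\langle u\rangle$. If $-\Delta u=\lambda u$, then $u^\perp$ solves the same equation, and $v=f^{1/2}\langle u\rangle$ solves
\begin{equation}\label{radial}
-v''+f^{-1/2}(f^{1/2})''\,v=\lambda v .
\end{equation}

Let $\mathbb H=\{z=x+iy:\ y>0\}$ be the hyperbolic plane. With $\gamma$ denoting Euler's constant, put
\[
a=\ln(4\pi)-\gamma=1.9538\ldots
\]
We will use the function
\begin{equation}\label{eis}
\mathcal E(z)=\sqrt y\,(\ln y-a)+4\sqrt y\sum_{n=1}^\infty d(n)K_0(2\pi ny)\cos(2\pi nx),
\end{equation}
where $d(n)$ is the number of divisors of $n$. It satisfies $-\Delta\mathcal E=\frac14\mathcal E$, and it is invariant under $PSL_2(\Z)$ and under $z\mapsto-\bar z$. Indeed, $\mathcal E$ is the value at $s=1/2$ of the completed Eisenstein series of the modular group \cite[Chapter 3]{Iw}. The constant term of that series is $\Lambda(2s)y^s+\Lambda(2-2s)y^{1-s}$, where
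\[
\Lambda(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)=\frac1{s-1}-\frac a2+O(s-1).
\]

Finally we need the following asymptotics of the hypergeometric function \cite[15.3.13]{AS}. For $b>0$ and $Y\to+\infty$,
\begin{equation}\label{hyper}
{}_2F_1(b,b;2b;-Y)=\frac{\Gamma(2b)}{\Gamma(b)^2}\,Y^{-b}\big(\ln Y+2\psi(1)-2\psi(b)+o(1)\big),
\end{equation}
where $\psi=\Gamma'/\Gamma$. One has $\psi(1)-\psi(\frac14)=3\ln2+\frac\pi2$ and $\psi(1)-\psi(\frac34)=3\ln2-\frac\pi2$.

\section{Construction of the surface}\label{sec2}

Let $\eps>0$ be small and $w\in\{2,6\}$. We equip the half-cylinder $\{(x,\rho):\ x\in\R/w\Z,\ \rho\geq0\}$ with the hyperbolic metric
\[
d\rho^2+(\eps/w)^2\cosh^2\!\rho\;dx^2 .
\]
Its boundary is a geodesic of length $\eps$. Define $\rho_w$ by $\sinh\rho_w\,\sinh\frac{\eps}{2w}=\frac12$. Through each point $(k,\rho_w)$, $k\in\Z/w\Z$, draw the geodesic orthogonal to the line $x=k$. By the formula for trirectangles \cite[Theorem 2.3.1]{Bu}, it meets the lines $x=k\pm\frac12$ at the angle $\pi/3$. These $w$ geodesic segments cut off a compact annulus $C_w\e$, which we call a \textit{cell}. Thus $C_w\e$ is a regular $w$-gon with angles $2\pi/3$ and with a hole in the middle.

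We use two kinds of \textit{pieces}:
\begin{itemize}
\item[-] the one-holed torus $T\e$, obtained by identifying the opposite sides of the hexagon $C_6\e$;
\item[-] the pair of pants $P\e$, obtained by gluing three copies of $C_2\e$ side to side, like three lunes of a sphere.
\end{itemize}
Exactly three corners meet at every vertex. Hence both pieces are smooth hyperbolic surfaces whose boundary consists of geodesics of length $\eps$.

Let $g\geq3$. Take a tree with $g$ vertices of degree one and $g-2$ vertices of degree three. Put a copy of $T\e$ at each vertex of degree one and a copy of $P\e$ at each of the others. Glue the boundary geodesics according to the edges, with arbitrary twists. We obtain a closed orientable hyperbolic surface $X\e$ of genus $g$, and we set $M\e=(X\e)\ab$. Since $g\geq3$, no two tori are adjacent.

All $2g-3$ gluing geodesics are separating, hence homologous to zero. If we cut $X\e$ along the sides of the hexagons, we obtain a sphere with $g$ holes in which every loop is homologous to zero in $X\e$. It is a period cell of $M\e$. We trivialize all flat line bundles over it and regard their sections as functions on it. The character $\theta$ then appears only as unimodular factors in the matching conditions on opposite sides of the hexagons.

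On each cell we also use the coordinates
\[
r=h-\rho,\qquad y=we^{r},\qquad\text{where } h=\ln(2/\eps).
\]
In these coordinates the metric is $y^{-2}dy^2+\big(y^{-1}+\eps^2y/(4w^2)\big)^2dx^2$, and the circle $r=\mathrm{const}$ has length
\[
f=\eps\cosh\rho=e^{-r}+\eps^2e^r/4 .
\]
As $\eps\to0$, the metric converges to that of $\mathbb H$ in $C^\infty_{\rm loc}$, and the points $(k,\rho_w)$ converge to $z=k+i$. The sides of the cells and the isometries pairing them therefore converge too. The limit cell is
\[
C_w^0=\{z\in\mathbb H:\ |z-k|\geq1\ \text{for all }k\in\Z\}/w\Z .
\]
The pieces converge, smoothly on compact sets, to a once-punctured torus $T^0$ and a thrice-punctured sphere $P^0$. These are glued from the cells $C_w^0$ in the same way as before. On them $f=e^{-r}$.

We fix $\eps_0\leq1/2$ so small that for $\eps\leq\eps_0$ each cell contains the cylinder $\{0\leq r\leq h\}$. We call this cylinder an \textit{end} of the piece. For $\eps=0$ the ends are the cusps $\{r\geq0\}$. Two ends glued along a geodesic form a \textit{collar}, on which we let $\rho$ run over $[-h,h]$. The \textit{core} $K_V$ of a piece $V$ is what remains of $V$ when the sets $\{r>1\}$ are removed.

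\begin{theorem}\label{th2}
There are absolute constants $\tau\in(0,1/2]$ and $C>0$ such that the following holds for all $g\geq3$ and $0<\eps\leq\eps_0$.
\begin{itemize}
\item[(i)] Let
\begin{equation}\label{tuning}
t=\frac{\pi j}{\ln(8/\eps)+\kappa},\qquad j\in\{1,2,3,\dots\},\quad 2.40\leq\kappa\leq2.44 .
\end{equation}
If $t\leq\tau$, then $\frac14+t^2\notin\sigma(-\Delta_{M\e})$.
\item[(ii)] For every $\lambda\in[\frac14,1]$ one has $\dist\big(\lambda,\sigma(-\Delta_{M\e})\big)\leq C/\ln(2/\eps)$.
\end{itemize}
\end{theorem}

\section{Proof of Theorem \ref{th2}}\label{sec3}

We describe a solution $u$ on each end by two numbers. With $v=f^{1/2}\langle u\rangle$, we set
\[
p=\partial_rv\big|_{r=0},\qquad q=-v\big|_{r=0},
\]
and call $\xi=(p,q)\in\mathbb C^2$ the \textit{data} of $u$ on this end.

In Subsection \ref{ss1} we find the restrictions that the limit pieces impose on the data. In Subsection \ref{ss2} we do the same for the collars. In Subsection \ref{ss3} we give a Hermitian form which vanishes on the data allowed by the pants and is positive on the data allowed by the collars and the tori. The proof is completed in Subsection \ref{ss4}.

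The letters $C$ and $c$ denote positive absolute constants. We will also use the numbers
\begin{equation}\label{numbers}
\begin{aligned}
\sigma&=-\ln6=-1.7917\ldots,&\qquad \mu&=a-\ln6=0.1620\ldots,\\
\alpha&=a-4\ln2=-0.8187\ldots,& \beta&=a-\ln2=1.2606\ldots
\end{aligned}
\end{equation}

\subsection{The limit pieces}\label{ss1}

\begin{definition}
Let $u$ be a smooth function on $P^0$, or a smooth section of a flat unitary line bundle over $T^0$. We call $u$ an \textit{admissible solution} if $-\Delta u=\frac14u$ and $u^\perp$ is square integrable on every end.
\end{definition}

On the part $\{y\geq1\}$ of a cell, the nonzero Fourier coefficients of an admissible solution are multiples of $\sqrt y\,K_0(2\pi|k|y/w)$, $k\neq0$. So $u^\perp$ and its derivatives decay exponentially in $y$. Equation (\ref{radial}) becomes $v''=0$, hence $v=pr-q$. In other words,
\begin{equation}\label{mean}
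\langle u\rangle=\sqrt{y/w}\,(p\ln y-\hat q)\quad\text{for }y\geq1,\qquad\text{where }\hat q=q+p\ln w .
\end{equation}

Let $\phi$ be a smooth function on $C_w^0$ such that $\phi^\perp$ and its derivatives decay exponentially. We put $\tilde\phi=\phi$ for $y<1$ and $\tilde\phi=\phi^\perp$ for $y>1$. For two such functions we define
\[
Q[\phi_1,\phi_2]=\int_{C_w^0\setminus\{y=1\}}\Big(\nabla\tilde\phi_1\cdot\overline{\nabla\tilde\phi_2}-\frac1{4y^2}\,\tilde\phi_1\overline{\tilde\phi_2}\Big)dx\,dy,\qquad Q[\phi]=Q[\phi,\phi],
\]
where $\nabla$ is the Euclidean gradient. No condition is imposed on the sides of the cell.

\begin{lemma}\label{lm1}
If $\langle\phi\rangle$ vanishes at $y=1$, then $Q[\phi]\geq\frac12\|\tilde\phi\|^2_{L_2(C_w^0)}$.
\end{lemma}

\begin{proof}
By the assumption, $\tilde\phi$ is continuous across $y=1$. The cell has the form $\{y\geq b(x)\}$ with $\sqrt3/2\leq b(x)\leq1$. Put
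\[
I(x)=\int_{b(x)}^\infty|\partial_y\tilde\phi|^2dy+\int_1^\infty|\tilde\phi|^2dy .
\]
For $y>1$ the function $\tilde\phi(\cdot,y)$ has mean zero on a circle of length $w<2\pi$. Hence $\int|\tilde\phi|^2dx\leq\int|\partial_x\tilde\phi|^2dx$ for these $y$, and therefore $\int I\,dx\leq\int|\nabla\tilde\phi|^2dx\,dy$.

Next, $|\tilde\phi(x,1)|^2\leq\int_1^\infty(|\partial_y\tilde\phi|^2+|\tilde\phi|^2)dy$. It follows that $|\tilde\phi(x,y)|^2\leq2I(x)$ for $b(x)\leq y\leq1$. Since $\int_{b(x)}^1y^{-2}dy\leq2/\sqrt3-1<1/6$, we get
\[
\int_{b(x)}^\infty|\tilde\phi|^2y^{-2}dy\leq\tfrac13I(x)+I(x).
\]
Integration in $x$ gives $\int|\nabla\tilde\phi|^2dx\,dy\geq\frac34\|\tilde\phi\|^2_{L_2(C_w^0)}$, which proves the lemma.
\end{proof}

The next lemma contains the excluded interval. Its left end $\sigma$ corresponds to the Dirichlet condition on the circle $y=1$. Its right end $\mu$ corresponds to the Neumann condition on the sides of the hexagon.

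\begin{lemma}\label{lm2}
Let $u$ be an admissible solution on $V\in\{T^0,P^0\}$, with data $\xi_e$ on the ends $e$ of $V$. Then
\begin{equation}\label{core}
\|u\|^2_{L_2(K_V)}\leq C\sum_e|\xi_e|^2 .
\end{equation}
If $V=T^0$ and $(p,q)\neq0$, then, for every flat unitary line bundle,
\begin{equation}\label{window}
q/p\in\big(\R\cup\{\infty\}\big)\setminus(\sigma,\mu).
\end{equation}
\end{lemma}

\begin{proof}
If $-\Delta\phi_1=\frac14\phi_1$ on a cell, then Green's formula, applied below and above $y=1$, gives
\begin{equation}\label{green}
Q[\phi_1,\phi_2]=\int_{\partial C_w^0}\partial_\nu\phi_1\,\overline{\phi_2}\,ds+w\,\Big(\partial_y\langle\phi_1\rangle\,\overline{\langle\phi_2\rangle}\Big)\Big|_{y=1}.
\end{equation}
We take $\phi_1=\phi_2=u$ and sum over the cells of $V$, which correspond to its ends. The integrals over paired sides cancel, because the bundle is unitary. By (\ref{mean}),
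\begin{equation}\label{Qu}
\sum_eQ_e[u]=\sum_e\Big(\tfrac12|\hat q_e|^2-p_e\overline{\hat q_e}\Big),
\end{equation}
where $Q_e$ is the form $Q$ on the cell containing $e$.

Let $E=w^{-1/2}\mathcal E$. By (\ref{eis}), it has $p=1$ and $\hat q=a$. It is invariant under the reflections in the circles $|z-k|=1$, so $\partial_\nu E=0$ on the sides of the cell. On the cell containing $e$ we put $\phi_e=u-(\hat q_e/a)E$. Then $\langle\phi_e\rangle$ vanishes at $y=1$, and (\ref{green}) gives
\[
Q_e[E,\phi_e]=0,\qquad Q_e[E]=\tfrac12a^2-a .
\]
Hence $Q_e[u]=Q_e[\phi_e]+(\frac12-\frac1a)|\hat q_e|^2$. Together with (\ref{Qu}) and Lemma \ref{lm1} this yields
\begin{equation}\label{key}
\frac1a\sum_e(\hat q_e-ap_e)\,\overline{\hat q_e}=\sum_eQ_e[\phi_e]\geq\frac12\sum_e\|\tilde\phi_e\|^2_{L_2(C_w^0)} .
\end{equation}

On each cell, $u$ is the sum of $\tilde\phi_e$, of $(\hat q_e/a)\tilde E$, and of the function (\ref{mean}) on $\{y>1\}$. So (\ref{core}) follows from (\ref{key}).

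If $V=T^0$, there is one cell and $w=6$. Then (\ref{key}) shows that $(q-\mu p)\overline{(q-\sigma p)}$ is real and non-negative. Its imaginary part is $(\sigma-\mu)\operatorname{Im}(p\bar q)$, so $q/p$ is real or infinite. The non-negativity now gives (\ref{window}).
\end{proof}

Let $\mathbf J$ be the $3\times3$ matrix with all entries equal to $1$, and let $\mathbf A=\alpha\mathbf I+(\ln2)\mathbf J$. The eigenvalues of $\mathbf A$ are $\alpha,\alpha,\beta$.

\begin{lemma}\label{lm3}
The data $\mathbf p=(p_1,p_2,p_3)$, $\mathbf q=(q_1,q_2,q_3)$ of an admissible solution on $P^0$ satisfy $\mathbf q=\mathbf A\mathbf p$.
\end{lemma}

\begin{proof}
The surface $P^0$ is isometric to $\Gamma(2)\backslash\mathbb H$, where $\Gamma(2)$ is the principal congruence subgroup of level $2$. Its cusps $\infty,0,1$ are parametrized by $z$, $-1/z$, $1-1/z$ with $x\in\R/2\Z$. In each case $r=\ln(y/2)$, since $r$ is determined by the length $e^{-r}$ of the horocycle.

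The function $U(z)=\mathcal E(2z)$ is $\Gamma(2)$-invariant, and $U(-1/z)=U(1-1/z)=\mathcal E(z/2)$. By (\ref{eis}) it is an admissible solution. It has $v=2(r+2\ln2-a)$ on the first end and $v=r-a$ on the other two. Its data are therefore
\[
\mathbf p'=(2,1,1),\qquad\mathbf q'=(2a-4\ln2,\,a,\,a)=\mathbf A\mathbf p' .
\]
Composing $U$ with isometries of $P^0$, we obtain admissible solutions with $\mathbf p'=(1,2,1)$ and $\mathbf p'=(1,1,2)$, again with $\mathbf q'=\mathbf A\mathbf p'$.

Apply Green's formula on $\{r\leq R\}$ to the given solution and one of these three, and let $R\to\infty$. We get $\sum_e(p_eq_e'-q_ep_e')=0$. Since $\mathbf A$ is symmetric, this means $(\mathbf A\mathbf p-\mathbf q)\cdot\mathbf p'=0$. The three vectors $\mathbf p'$ span $\mathbb C^3$, so $\mathbf q=\mathbf A\mathbf p$.
\end{proof}

\subsection{The collars}\label{ss2}

From now on, until the proof of (ii), the numbers $t\leq1/2$ and $\eps$ are related by (\ref{tuning}). Since $j\geq1$, we have $\eps\leq8\exp(2.44-\pi/t)$, so $\eps\to0$ as $t\to0$. Unless another limit is indicated, $o(1)$ denotes a quantity that tends to zero as $t\to0$, uniformly in all other parameters ($j$, $\kappa$, $g$, the tree, the twists and the character).

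Let $\mathcal T_\kappa:(p,q)\mapsto(p',q')$ be the invertible linear map defined by
\begin{equation}\label{transfer}
q=-\kappa p+\frac\pi2\,p',\qquad q'=\frac\pi2\,p-\kappa p' .
\end{equation}

\begin{lemma}\label{lm4}
Let $-\Delta u=(\frac14+t^2)u$ on a collar, and let $\xi,\xi'$ be the data of $u$ on its two ends. Then $|\xi'-\mathcal T_\kappa\xi|\leq o(1)|\xi|$.
\end{lemma}

\begin{proof}
On the collar, equation (\ref{radial}) reads
\begin{equation}\label{ode}
-v''+Wv=t^2v,\qquad W(\rho)=\frac1{4\cosh^2\rho},\qquad|\rho|\leq h .
\end{equation}
Let $v_+$ be the even solution with $v_+(0)=1$, and $v_-$ the odd solution with $v_-'(0)=1$. For $t=0$ the substitution $Y=\sinh^2\rho$ gives
\[
v_+=\sqrt{\cosh\rho}\;{}_2F_1(\tfrac14,\tfrac14;\tfrac12;-Y),\qquad
v_-=\sqrt{\cosh\rho}\,\sinh\rho\;{}_2F_1(\tfrac34,\tfrac34;\tfrac32;-Y).
\]
By (\ref{hyper}) there are constants $k_\pm>0$ such that, for $t=0$,
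\begin{equation}\label{zero}
v_\pm(\rho)-k_\pm\Big(\rho+\ln4\pm\frac\pi2\Big)\to0\qquad\text{as }\rho\to+\infty .
\end{equation}

For $t\geq0$ and $\rho\geq0$ we write
\[
v_\pm=c_1\frac{\sin t\rho}t+c_2\cos t\rho,\qquad v_\pm'=c_1\cos t\rho-c_2\,t\sin t\rho,
\]
where $\frac{\sin t\rho}{t}$ means $\rho$ if $t=0$. Then $c_1'=Wv_\pm\cos t\rho$ and $c_2'=-Wv_\pm\frac{\sin t\rho}t$. This is a linear system for $(c_1,c_2)$ whose initial values do not depend on $t$. Its coefficients are continuous in $t$ and bounded by $(1+\rho)^2e^{-2\rho}$. By Gronwall's inequality, $(c_1,c_2)$ has a limit as $\rho\to\infty$, approached exponentially fast. By the same inequality and dominated convergence, $(c_1,c_2)$ converges uniformly on $[0,\infty)$, as $t\to0$, to the solution for $t=0$. Since $h\to\infty$ as $t\to0$, (\ref{zero}) gives
\[
c_1(h)=k_\pm+o(1),\qquad c_2(h)=k_\pm\Big(\ln4\pm\frac\pi2\Big)+o(1).
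\]

By (\ref{tuning}), $th=\pi j-t(\kappa+\ln4)$. Therefore
\[
(-1)^jv_\pm(h)=k_\pm\Big(-\kappa\pm\frac\pi2\Big)+o(1),\qquad(-1)^jv_\pm'(h)=k_\pm+o(1).
\]
On the end $\rho\geq0$ we have $r=h-\rho$, so $p=-v'(h)$ and $q=-v(h)$. Splitting $v$ into its even and odd parts, we obtain
\[
q\pm q'=b_\pm(p\pm p'),\qquad b_\pm=\frac{v_\pm(h)}{v_\pm'(h)}=-\kappa\pm\frac\pi2+o(1).
\]
These are the equations (\ref{transfer}) with $-\kappa$ and $\frac\pi2$ replaced by $\frac12(b_++b_-)$ and $\frac12(b_+-b_-)$. Solving them for $(p',q')$ proves the lemma.
\end{proof}

\subsection{Incompatibility of the limit conditions}\label{ss3}

For $\xi=(p,q)$ we put
\[
\mathcal F(\xi)=\operatorname{Re}\Big[(q-\alpha p)\overline{(q-\beta p)}\Big].
\]

\begin{lemma}\label{lm5}
Let $2.40\leq\kappa\leq2.44$.
\begin{itemize}
\item[(a)] The data of an admissible solution on $P^0$ satisfy $\mathcal F(\xi_1)+\mathcal F(\xi_2)+\mathcal F(\xi_3)=0$.
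\item[(b)] If $\xi'=\mathcal T_\kappa\xi$, then $\mathcal F(\xi)+\mathcal F(\xi')\geq c\,(|\xi|^2+|\xi'|^2)$.
\item[(c)] If $\xi$ is the data of an admissible solution on $T^0$ and $\xi'=\mathcal T_\kappa\xi$, then $\mathcal F(\xi')\geq c\,(|\xi|^2+|\xi'|^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) This follows from Lemma \ref{lm3}, because $\mathbf A$ is real symmetric and $(\mathbf A-\alpha\mathbf I)(\mathbf A-\beta\mathbf I)=0$.

(b) By (\ref{transfer}), $(q,q')=\mathbf B(p,p')$, where $\mathbf B$ is a real symmetric matrix with eigenvalues
\[
-\kappa\pm\pi/2<-0.829<\alpha<\beta .
\]
So $(\mathbf B-\alpha\mathbf I)(\mathbf B-\beta\mathbf I)$ is positive definite, uniformly in $\kappa$. Its quadratic form at $(p,p')$ equals $\mathcal F(\xi)+\mathcal F(\xi')$.

(c) Let $\xi\neq0$ satisfy (\ref{window}), and put $s=q/p$, $s'=q'/p'$. By (\ref{transfer}),
\[
s'=\Phi(s),\qquad\Phi(s)=-\kappa+\frac{\pi^2/4}{s+\kappa}.
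\]
The map $\Phi$ is a bijection of $\R\cup\{\infty\}$. Since $\sigma+\kappa>0$, it is continuous and decreasing on $[\sigma,\mu]$. Hence $s'\notin(\Phi(\mu),\Phi(\sigma))$. From (\ref{numbers}) and $2.467<\pi^2/4<2.468$ we get
\[
\Phi(\mu)<-2.40+\frac{2.468}{2.562}<-1.43<\alpha,\qquad
\Phi(\sigma)>-2.44+\frac{2.467}{0.649}>1.36>\beta .
\]
So $\mathcal F(\xi')=|p'|^2(s'-\alpha)(s'-\beta)>0$ if $p'\neq0$, and $\mathcal F(\xi')=|q'|^2>0$ if $p'=0$. The set of pairs $(\kappa,\xi)$ with $|\xi|=1$ and $\xi$ satisfying (\ref{window}) is compact. By homogeneity this gives a uniform constant $c$.
\end{proof}

\subsection{End of the proof}\label{ss4}

Let $u$ be an eigensection of $-\Delta^\theta_{X\e}$ with eigenvalue $\lambda=\frac14+t^2$, and let $\xi_e$ be its data on the end $e$. For a piece $V$ we put
\[
n_V=\|u\|_{L_2(K_V)},\qquad N_V^2=n_V^2+\sum_{V'\text{ adjacent to }V}n_{V'}^2 .
\]
On an end $e$ of $V$ we have $\int_0^1|v|^2dr\leq n_V^2$. Since equation (\ref{ode}) has bounded coefficients,
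\begin{equation}\label{databound}
|\xi_e|\leq Cn_V .
\end{equation}

\begin{lemma}\label{lm6}
For every piece $V$ there is an admissible solution on the corresponding limit piece whose data $\xi_e^0$ and whose $L_2$-norm $n_V^0$ over the core satisfy
\[
|n_V-n_V^0|+\sum_{e\subset V}|\xi_e-\xi_e^0|\leq o(1)\,N_V .
\]
\end{lemma}

\begin{proof}
We first estimate $u^\perp$ on the collar $Z$ joining $V$ to an adjacent piece $V'$. Let $\eta=\min\{r,1\}$ on both ends of $Z$. Since $u^\perp$ solves the equation and $\eta$ vanishes on $\partial Z$,
\[
\|\nabla(\eta u^\perp)\|^2_{L_2(Z)}-\lambda\|\eta u^\perp\|^2_{L_2(Z)}=\|u^\perp\nabla\eta\|^2_{L_2(Z)}\leq n_V^2+n_{V'}^2 .
\]
The circles $r=\mathrm{const}$ in $Z$ have length at most $2$, and $u^\perp$ has mean zero on them. So the first term is at least $\pi^2\|\eta u^\perp\|^2_{L_2(Z)}$. As $\lambda\leq1/2$, we obtain
\begin{equation}\label{perp}
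\|\eta u^\perp\|_{L_2(Z)}\leq N_V .
\end{equation}

Suppose that the lemma is false. Then there are $\delta>0$ and a sequence of surfaces, eigensections and pieces $V$, with $t\to0$ and $N_V=1$, for which the left-hand side exceeds $\delta$ for every admissible solution. After passing to a subsequence, all these pieces are of the same kind, and the restrictions of the characters to them converge.

By (\ref{databound}), (\ref{ode}) and (\ref{perp}), the sections are bounded in $L_2$ on $V\cap\{r\leq R\}$ for every $R$. The metrics converge smoothly on these sets. By interior elliptic estimates, a subsequence converges in $C^\infty_{\rm loc}$ to a solution of $-\Delta u=\frac14u$ on the limit piece. This solution is admissible by (\ref{perp}) and Fatou's lemma. The data and the norms over the core converge to those of the limit, which is a contradiction.
\end{proof}

\textit{Proof of (i).} Suppose that $\frac14+t^2\in\sigma(-\Delta_{M\e})$. By (\ref{floquet}) there is an eigensection $u$ as above. It is real-analytic, so it does not vanish identically on the cores, and we normalize it by $\sum_Vn_V^2=1$. Then $\sum_VN_V^2\leq4$.

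For a family $\boldsymbol\xi=(\xi_e)$ indexed by all ends we put
\[
\|\boldsymbol\xi\|^2=\sum_e|\xi_e|^2,\qquad S(\boldsymbol\xi)=\sum_{e\text{ is an end of a pair of pants}}\mathcal F(\xi_e).
\]
Let $\boldsymbol\xi$ be the data of $u$, and let $\boldsymbol\xi^0$ be the data given by Lemma \ref{lm6}. By (\ref{databound}) and that lemma,
\[
\|\boldsymbol\xi\|\leq C,\qquad\|\boldsymbol\xi-\boldsymbol\xi^0\|=o(1),\qquad\sum_V(n_V^0)^2=1+o(1).
\]
Together with (\ref{core}) and Lemma \ref{lm5}(a), this shows that for small $t$
\begin{equation}\label{first}
c\leq\|\boldsymbol\xi^0\|\leq C,\qquad S(\boldsymbol\xi^0)=0 .
\end{equation}

Each collar joins either two pairs of pants or a torus and a pair of pants. We name its ends $e,e'$ so that $e'$ belongs to a pair of pants, and define
\[
\xi^1_e=\xi_e^0,\qquad\xi^1_{e'}=\mathcal T_\kappa\xi_e^0 .
\]
By Lemma \ref{lm4}, $\|\boldsymbol\xi^1-\boldsymbol\xi^0\|=o(1)$. We apply Lemma \ref{lm5}(b) to the collars of the first type and Lemma \ref{lm5}(c) to those of the second. Summing over all collars, we get
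\[
c\,\|\boldsymbol\xi^1\|^2\leq S(\boldsymbol\xi^1)=S(\boldsymbol\xi^0)+o(1)=o(1).
\]
This contradicts the lower bound in (\ref{first}) when $t$ is small. All constants and all terms $o(1)$ are uniform, so the contradiction occurs for $t\leq\tau$ with an absolute constant $\tau>0$.

\medskip
\textit{Proof of (ii).} Write $\lambda=\frac14+k^2$ with $0\leq k<1$, and fix a nonzero $\chi\in C_0^\infty(\frac12,1)$. On one collar put
\[
u=f^{-1/2}v,\qquad v(\rho)=\chi(\rho/h)e^{ik\rho}.
\]
The collar lifts isometrically to $M\e$, so we may regard $u$ as a compactly supported function on $M\e$. On the support of $v$ we have $W\leq e^{-h}$. Hence
\[
\|(-\Delta-\lambda)u\|_{L_2(M\e)}=\|-v''+Wv-k^2v\|_{L_2(\R)}\leq Ch^{-1}\|v\|_{L_2(\R)}=Ch^{-1}\|u\|_{L_2(M\e)},
\]
and (ii) follows from the spectral theorem. Theorem \ref{th2} is proved.\qed

\section{End of the proof of Theorem \ref{th1}: choice of $\eps$ and concluding remarks}\label{sec4}

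Let $\tau$ be the constant of Theorem \ref{th2}, and put $t_i=\sqrt{\lambda_i-1/4}\in(0,\tau]$. By Dirichlet's theorem on simultaneous approximation, there are arbitrarily large numbers $H$ and positive integers $j_1,\dots,j_m$ such that
\[
\Big|\frac{\pi j_i}{t_i}-H\Big|\leq0.02,\qquad i=1,\dots,m .
\]
We set
\begin{equation}\label{choice}
\eps=8\exp(2.42-H),\qquad X=X\e .
\end{equation}
Then each $t_i$ has the form (\ref{tuning}), with $j=j_i$ and $\kappa=2.42+\pi j_i/t_i-H$. By Theorem \ref{th2}(i), none of the $\lambda_i$ belongs to $\sigma(-\Delta_{X\ab})$.

The spectrum contains $0$ and is unbounded, so each $\lambda_i$ lies in a gap. If $H$ is large enough, Theorem \ref{th2}(ii) shows that the spectrum meets every interval $(\lambda_i,\lambda_{i+1})$. The $m$ gaps are therefore different, and Theorem \ref{th1} is proved.\qed

\begin{remark}
The choice (\ref{choice}) does not depend on the genus, the tree or the twists. Moreover, by the min-max principle, a bi-Lipschitz change of the metric with constant close to $1$ multiplies all eigenvalues of all operators $-\Delta_X^\theta$ by factors close to $1$. The counterexamples therefore contain a non-empty open subset of the moduli space of surfaces of genus $g$, for every $g\geq3$.
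\end{remark}

\begin{remark}
For small $\eps$ the manifold $M\e$ has at least $c\ln(1/\eps)$ gaps. Indeed, take the numbers (\ref{tuning}) with $\kappa=2.42$ that lie in $[\tau/2,\tau]$. There are at least $c\ln(1/\eps)$ of them, and the corresponding points $\frac14+t^2$ are at mutual distances at least $c/\ln(1/\eps)$. By Theorem \ref{th2}(ii), one gap contains only a bounded number of these points.
\end{remark}

\begin{remark}\label{rem-open}
The argument does not cover genus two, where two tori are joined by a single collar. In that case we would need $\Phi$ to map the complement of $(\sigma,\mu)$ into $(\sigma,\mu)$. Both fixed points $-\kappa\pm\pi/2$ of $\Phi$ would then lie in $(\sigma,\mu)$, which is impossible because $\mu-\sigma=a<\pi$. We also do not know whether $\sigma(-\Delta_{X\ab})$ can have gaps in $[0,1/4]$ or at high energies. The constant $\tau$ comes from a compactness argument, and we have not computed it.
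\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} M. Abramowitz, I. A. Stegun, Handbook of Mathematical Functions, National Bureau of Standards, Washington, 1964.

\bibitem{AGQ} H. Ammari, Y. Gao, J. Qiu, The Maxwell Bethe-Sommerfeld problem I: Thin-layer induction and results for planar TE modes, arXiv:2611.20188.

\bibitem{Bu} P. Buser, Geometry and Spectra of Compact Riemann Surfaces, Birkh\"auser, Boston, 1992.

\bibitem{CdV} Y. Colin de Verdi\`ere, Pseudo-laplaciens II, Ann. Inst. Fourier 33 (1983) 87--113.

\bibitem{DH} E. B. Davies, E. M. Harrell II, Conformally flat Riemannian metrics, Schr\"odinger operators, and semiclassical approximation, J. Differential Equations 66 (1987) 165--188.

\bibitem{Green} E. L. Green, Spectral theory of Laplace-Beltrami operators with periodic metrics, J. Differential Equations 133 (1997) 15--29.

\bibitem{Hej} D. A. Hejhal, Regular $b$-groups, degenerating Riemann surfaces, and spectral theory, Mem. Amer. Math. Soc. 88 (1990), no. 437.

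\bibitem{HN} Yu. Higuchi, Y. Nomura, Spectral structure of the Laplacian on a covering graph, European J. Combin. 30 (2009) 570--585.

\bibitem{HS} Yu. Higuchi, T. Shirai, Some spectral and geometric properties for infinite graphs, Contemp. Math. 347 (2004) 29--56.

\bibitem{Iw} H. Iwaniec, Spectral Methods of Automorphic Forms, 2nd ed., Amer. Math. Soc., Providence, 2002.

\bibitem{Ji} L. Ji, Spectral degeneration of hyperbolic Riemann surfaces, J. Differential Geom. 38 (1993) 263--313.

\bibitem{Kh} A. Khrabustovskyi, Periodic Riemannian manifold with preassigned gaps in spectrum of Laplace-Beltrami operator, J. Differential Equations 252 (2012) 2339--2369; arXiv:1105.2431.

\bibitem{Ku} P. Kuchment, An overview of periodic elliptic operators, Bull. Amer. Math. Soc. 53 (2016) 343--414; arXiv:1510.00971.

\bibitem{LaxP} P. D. Lax, R. S. Phillips, Scattering Theory for Automorphic Functions, Princeton University Press, Princeton, 1976.

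\bibitem{LP} F. Lled\'o, O. Post, Existence of spectral gaps, covering manifolds and residually finite groups, Rev. Math. Phys. 20 (2008) 199--231.

\bibitem{Post} O. Post, Periodic manifolds with spectral gaps, J. Differential Equations 187 (2003) 23--45.

\bibitem{SA} J. H. Schenker, M. Aizenman, The creation of spectral gaps by graph decoration, Lett. Math. Phys. 53 (2000) 253--262.

\bibitem{ST} R. Schoen, H. Tran, Complete manifolds with bounded curvature and spectral gaps, J. Differential Equations 261 (2016) 2584--2606.

\bibitem{Su} T. Sunada, Discrete geometric analysis, in: Analysis on Graphs and Its Applications, Proc. Sympos. Pure Math. 77, Amer. Math. Soc., Providence, 2008, 51--83.

\bibitem{Wol} S. A. Wolpert, Spectral limits for hyperbolic surfaces I, II, Invent. Math. 108 (1992) 67--89, 91--129.

\end{thebibliography}

\end{document}
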